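# Two-species annihilation with unequal densities: The exact decay rate in one dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $0<a<b$. Particles of types $A$ and $B$ start from Poisson fields on $\mathbb Z$ with densities $a$ and $b$ and perform independent simple random walks. Particles of opposite types annihilate when they meet. Bramson and Lebowitz showed that the logarithm of the $A$-density at time $t$ has order $-\sqrt t$. We prove that its quotient by $\sqrt t$ converges, and we identify the limit by a variational formula for a controlled heat equation whose solution changes sign. For every $a>0$, the rate is strictly smaller than the rate for one particle among moving traps of density $b-a$. We also compute its asymptotics as $a\downarrow0$ and as $a\uparrow b$. The main step converts the survival of a single particle into the survival of macroscopic mass, at negligible cost.

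## 1. Introduction

This paper determines the exact logarithmic rate at which the minority species disappears in the reaction $A+B\to\emptyset$ on the line. The reaction is a standard example of the failure of mean-field kinetics. The rate equations predict exponential decay, whereas the true decay in one dimension is stretched exponential and is governed by rare events. Its order has been known since the work of Bramson and Lebowitz [BL88, BL91]. As far as we know, both the existence and the value of the constant have remained open.

It is tempting to regard a late $A$-particle as a single walker among independent traps of density $b-a$, a problem that has been solved. However, a surplus of $A$-particles in an interval of length $\sqrt t$ has a cost of the same order as keeping the traps away. Both effects therefore enter the constant, and they interact through the reaction.

We describe them by a large-deviation functional for the signed density. There are two obstacles. The signed density does not see one surviving particle, and the functional degenerates where the density changes sign. Most of the paper is devoted to these two points.

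### 1.1 Annihilating random walks

Fix $0<a<b$ and put $c=b-a$. Place independent Poisson$(a)$ numbers of $A$-particles and Poisson$(b)$ numbers of $B$-particles on the sites of $\mathbb Z$. Give each particle an independent trajectory of a continuous-time simple random walk with jump rate one. Whenever living particles of both types share a site, including at time zero, uniformly chosen pairs of opposite types die until at most one type is left there.

In any bounded time interval, infinitely many edges on either side of the origin are crossed by no trajectory. Hence the process is well defined. We study
$$\varrho(t)=\mathbb E\big[\text{number of living $A$-particles at the origin at time }t\big].$$
By [BL91], there is a constant $C$ such that, for large $t$,
$$\exp\Big\{-C\,\frac{(b-a)^2}{b}\sqrt t\Big\}\le \varrho(t)\le \exp\Big\{-\frac1C\,\frac{(b-a)^2}{b}\sqrt t\Big\}.\tag{1.1}$$

### 1.2 Main results

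Write $H_b(y)=y\log(y/b)-y+b$ for the Poisson rate function. Define
$$\Lambda(\theta)=b(e^\theta-1)+a(e^{-\theta}-1),\qquad 
S(u)=\sup_{\theta\in\mathbb R}\{\theta u-\Lambda(\theta)\}=\min_{y-z=u}\{H_b(y)+H_a(z)\}.\tag{1.2}$$
The function $S$ is convex and vanishes only at $c$.

A *control* is a pair $(u_0,v)$ with $u_0-c\in C_c^\infty(\mathbb R)$ and $v\in C_c^\infty([0,1]\times\mathbb R)$. Its *profile* is the bounded weak solution $u$ of
$$\partial_su=\tfrac12\partial_x^2u-\partial_x(|u|v),\qquad u(0,\cdot)=u_0 .\tag{1.3}$$
Let $P_s$ be the Brownian semigroup, with kernel $p_s$. For bounded functions, (1.3) is equivalent to
$$u(s)=P_su_0-\int_0^s\partial_xP_{s-r}\big(|u|v\big)(r)\,dr.\tag{1.4}$$
Since $\|\partial_xP_rf\|_\infty\le r^{-1/2}\|f\|_\infty$, Picard iteration gives a unique bounded solution, and this solution is continuous. Put
$$\lambda(a,b)=\inf\Big\{\int_{\mathbb R} S(u_0)\,dx+\frac12\int_0^1\!\!\int_{\mathbb R}|u|v^2\,dx\,ds\;:\;(u_0,v)\text{ a control},\ \inf_xu(1,x)<0\Big\}.\tag{1.5}$$
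We call the minimized expression the *cost* of the control.

**Theorem 1.1 (Decay of the minority density).** *Let $0<a<b$.*

*(i) We have*
$$\lim_{t\to\infty}\frac1{\sqrt t}\log\varrho(t)=-\lambda(a,b).\tag{1.6}$$

*(ii) With $\zeta(x)=\max\{\sqrt{a/b},\,\operatorname{erf}(|x|/\sqrt2)\}$,*
$$\sqrt{\frac8\pi}\,\big(\sqrt b-\sqrt a\big)^2\le\lambda(a,b)\le\int_{\mathbb R}(1-\zeta)\Big(b-\frac a\zeta\Big)dx<\sqrt{\frac8\pi}\,(b-a).\tag{1.7}$$

*(iii) For fixed $b$,*
$$\lim_{a\downarrow0}\lambda(a,b)=\sqrt{\frac8\pi}\;b,\qquad\quad \lambda(a,b)\sim\frac{\sqrt\pi}2\,\frac{(b-a)^2}{b}\quad\text{as }a\uparrow b.\tag{1.8}$$

Earlier work is discussed in Section 1.4. Section 1.5 explains formula (1.5) informally, and Section 2 contains the proof.

### 1.3 Remarks

**Remark 1.2 (Comparison with moving traps).** One walker among independent moving traps of density $c$ survives until time $t$ with probability $\exp\{-(1+o(1))\,c\sqrt{8t/\pi}\}$; see [BB02, DGRS12]. By (1.7), this underestimates $\varrho(t)$ on the exponential scale for every $a>0$. The trapping constant is recovered in the limit $a\downarrow0$. ◇

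**Remark 1.3 (Dependence on the densities).** Multiplying $a$, $b$ and $u$ by the same factor multiplies the cost by that factor. Hence $\lambda(a,b)=b\,\lambda(a/b,1)$. The quotient $b\lambda(a,b)/(b-a)^2$, which (1.1) bounds on both sides, is not constant. It tends to $\sqrt{8/\pi}\approx1.596$ as $a/b\to0$ and to $\sqrt\pi/2\approx0.886$ as $a/b\to1$. ◇

**Remark 1.4 (Restrictions).** We have no closed expression for $\lambda$ at intermediate values of $a/b$. As in [BL91], both species have the same jump rate. This makes the diffusion term in (1.3) linear, which our proof uses. ◇

### 1.4 Literature remarks

The role of density fluctuations in this reaction was recognized by Ovchinnikov and Zeldovich [OZ78] and by Toussaint and Wilczek [TW83]. Bramson and Lebowitz [BL88, BL91] established the order of decay in all dimensions, for equal and for unequal densities. Their bound (1.1) is the closest earlier result. For unequal jump rates, see [CRS18].

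Exact constants have been found for the trapping problem, in which the $B$-particles are never consumed. Bray and Blythe [BB02] obtained the one-dimensional constant, assuming that the best strategy for the walker is to stay at rest. This *Pascal principle* was proved by Moreau, Oshanin, Bénichou and Coppey [MOBC04]. Drewitz, Gärtner, Ramírez and Sun [DGRS12] gave a rigorous treatment in continuous time. We need the principle only for the first inequality in (1.7).

Functionals like (1.5) belong to the theory of hydrodynamic large deviations [KOV89, BDGJL15]. Our change of measure and our exponential martingales follow Kipnis, Olla and Varadhan [KOV89]. A known difficulty in that theory is to approximate an arbitrary profile of finite cost by profiles with smooth controls. For zero-range processes, Fehrman and Gess [FG23] resolved it by an $L^1$-theory for equations with a square-root coefficient and an $L^2$ control. We adopt this point of view, for profiles that change sign and satisfy only a differential inequality. The comparison argument uses the convex functions of Yamada and Watanabe [YW71].

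### 1.5 Heuristic derivation of Theorem 1.1

This section is not used in the proof. Rescale space and particle numbers by $N=\sqrt t$ and time by $t$. Let $u$ be the density of $B$ minus the density of $A$. By Cramér's theorem, an initial profile $u_0$ has probability roughly $\exp\{-N\int S(u_0)\}$.

On this scale the reaction is instantaneous. The species therefore occupy disjoint regions, and the total density is $|u|$. Give the $B$-particles drift $v$ and the $A$-particles drift $-v$. This produces the signed current $|u|v$ and has probability roughly $\exp\{-\frac N2\iint|u|v^2\}$. Annihilation does not change $u$, so (1.3) holds. Finally, $A$-particles remain at the end if $u(1,\cdot)$ is negative somewhere. This suggests (1.5).

The argument overlooks that one $A$-particle may survive while $u\ge0$ everywhere. Such a particle still separates the $B$-particles on its left from those on its right, and this order persists in the limit. We will use it to open a thin empty corridor by deleting a small mass of $B$-trajectories. A much smaller, but still macroscopic, mass of $A$-particles can then be sent through the corridor.

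## 2. Proof of Theorem 1.1

After some preparation in Section 2.1, we prove the lower bound in (1.6) in Section 2.2 and the upper bound in Section 2.3. Parts (ii) and (iii) follow in Section 2.4. We abbreviate $\lambda=\lambda(a,b)$.

### 2.1 Empirical measures and segregation

Put $N=\sqrt t$, and divide space by $N$ and time by $N^2$. Each particle then has a path $X\in\Omega=C([0,1],\mathbb R)$, obtained by linear interpolation between jumps. The interpolation changes positions by at most $1/N$, and the path continues after the particle has died. Each particle also has a lifetime $\tau\in\mathbb T=[0,1]\cup\{\infty\}$, where the isolated point $\infty$ means that it is alive at the end. Define
$$Q_A^N=\frac1N\sum_{A\text{-particles}}\delta_{(X,\tau)},\qquad Q_B^N=\frac1N\sum_{B\text{-particles}}\delta_{(X,\tau)}.$$

Let $\Omega_\ell$ be the set of paths that meet $[-\ell,\ell]$. A function is *local* if it vanishes for $X\notin\Omega_\ell$, for some $\ell$. Convergence of measures is tested against bounded continuous local functions. The $A$-paths and the $B$-paths form Poisson processes with intensities $aNW_N$ and $bNW_N$. By Donsker's theorem and exponential tail bounds, $W_N\to W$, where $W$ is Wiener measure with Lebesgue-distributed starting point.

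To a measure $Q$ on $\Omega\times\mathbb T$ we associate
$$\rho^0(dx)=Q(X_0\in dx),\qquad \rho(s,dx)=Q(X_s\in dx,\ \tau>s),\qquad \kappa=Q\big(\tau\le1,\ (\tau,X_\tau)\in\cdot\,\big).$$
Lebesgue densities are denoted by the same letters, and subscripts $A,B$ are inherited from $Q$. For $f\in C_c^\infty([0,1]\times\mathbb R)$, put
$$M_f=f(\tau\wedge1,X_{\tau\wedge1})-f(0,X_0)-\int_0^{\tau\wedge1}\big(\partial_sf+\tfrac12\partial_x^2f\big)(s,X_s)\,ds,$$
$$Z_f=M_f-\frac12\int_0^{\tau\wedge1}(\partial_xf)^2(s,X_s)\,ds .$$
These functions are bounded, continuous and local, and
$$\int M_f\,dQ=\langle f(1),\rho(1)\rangle+\langle f,\kappa\rangle-\langle f(0),\rho^0\rangle-\int_0^1\big\langle\partial_sf+\tfrac12\partial_x^2f,\ \rho(s)\big\rangle\,ds.\tag{2.1}$$
Since particles die in pairs, every limit $(Q_A,Q_B)$ of the empirical measures satisfies $\kappa_A=\kappa_B$.

For $\ell\in\mathbb N$ and dyadic $\delta\le1$, divide $[-\ell,\ell)$ into cells of length $\delta$. In each cell take the smaller of the numbers of living $A$- and $B$-particles at time $s$. Let $Y_{\ell,\delta}(s)$ be the sum of these minima.

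**Lemma 2.1 (Segregation).** *There are constants $c_0>0$ and $C_\ell$, not depending on $\delta$, such that for all $N\ge N_0(\delta)$,*
$$\mathbb E\exp\Big\{c_0\delta^{-2}\int_0^1Y_{\ell,\delta}(s)\,ds\Big\}\le e^{C_\ell N}.\tag{2.2}$$

*Proof.* For large $N$, two rescaled walks that start in the same cell meet within time $\delta^2$ with probability at least an absolute constant $p>0$.

Fix $s\in[0,\delta^2)$ and put $Y_k=Y_{\ell,\delta}(s+k\delta^2)$ for $0\le k<\delta^{-2}$. At time $s+k\delta^2$, choose $Y_k$ disjoint pairs of living particles of opposite types, each pair within one cell. Let $n_k$ be the number of these pairs whose trajectories meet during the next $\delta^2$ time units. Given the past, $n_k$ dominates a binomial variable with parameters $Y_k$ and $p$. Hence the conditional mean of $e^{-n_k}$ is at most $e^{-pY_k/2}$.

In each pair counted by $n_k$, at least one particle dies during that period. Therefore $\sum_kn_k\le V$, where $V$ is the number of paths in $\Omega_\ell$. It follows that $\mathbb E\exp\{\frac p2\sum_kY_k-V\}\le1$. The variable $V$ is Poisson with mean $O(\ell N)$, so the Cauchy–Schwarz inequality gives $\mathbb E\exp\{\frac p4\sum_kY_k\}\le e^{C_\ell N}$. Now average over $s$ and apply Jensen's inequality. ∎

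Suppose that a sequence of realizations of $(Q_A^N,Q_B^N)$ converges, and that the limiting measures $\rho_A(s)$ and $\rho_B(s)$ have densities. For an open interval $I$, the set $\{X_s\in I,\ \tau>s\}$ is open. Fatou's lemma thus gives
$$\int_0^1\!\!\int_{-\ell}^{\ell}\rho_A\wedge\rho_B\,dx\,ds\le\liminf_{N\to\infty}\frac1N\int_0^1Y_{\ell,\delta}(s)\,ds.\tag{2.3}$$

### 2.2 Proof of the lower bound in (1.6)

Fix a control $(u_0,v)$ with cost $J$ whose profile satisfies $\inf u(1,\cdot)<0$. Define $\theta\in C_c^\infty(\mathbb R)$ by $\Lambda'(\theta)=u_0$.

We introduce a new law $\widehat{\mathbb P}$. The initial intensities of $B$ and $A$ are $be^{\theta}$ and $ae^{-\theta}$. In rescaled variables, $B$-trajectories jump by $\pm1/N$ at rates $\frac12N^2(1\pm v/N)$, and $A$-trajectories do so at rates $\frac12N^2(1\mp v/N)$.

Under $\widehat{\mathbb P}$, the path marginals of $Q_B^N$ and $Q_A^N$ converge in probability. Their limits are the laws of Brownian motion with drifts $v$ and $-v$, started from the two initial intensities. These limits have uniformly bounded densities at fixed times. Since $\mathbb T$ is compact, $(Q_A^N,Q_B^N)$ is tight, and $\rho_A,\rho_B$ are bounded for every limit in law.

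Let $\mathcal H_N$ be the relative entropy of $\widehat{\mathbb P}$ with respect to $\mathbb P$ on the $\sigma$-field generated by the lifetimes and the random walks stopped at $\tau\wedge1$. Girsanov's formula for jump processes gives
$$\frac{\mathcal H_N}N=\int S(u_0)\,dx+\frac12\,\widehat{\mathbb E}\int_0^1\big\langle v^2(s),\ \rho_A^N(s)+\rho_B^N(s)\big\rangle\,ds+o(1).\tag{2.4}$$
In particular, $\mathcal H_N=O(N)$. The entropy inequality and (2.2) imply $\widehat{\mathbb E}\int_0^1Y_{\ell,\delta}\le C_\ell'\delta^2N$. By (2.3), applied in a Skorokhod representation, every limit satisfies $\rho_A\rho_B=0$ almost everywhere.

Apply Dynkin's formula to each particle up to time $\tau\wedge 1$. The sum of the resulting martingales, divided by $N$, has variance $O(1/N)$. Every limit therefore satisfies
$$\int M_f\,dQ_B=\iint v\,\partial_xf\,\rho_B,\qquad \int M_f\,dQ_A=-\iint v\,\partial_xf\,\rho_A .$$
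Subtract these identities and use (2.1). The terms with $\kappa$ cancel, and $\rho_A+\rho_B=|\rho_B-\rho_A|$. Thus $\rho_B-\rho_A$ is a bounded weak solution of (1.3), with terminal value $\rho_B(1)-\rho_A(1)$. By uniqueness it equals $u$, also at time one.

This has two consequences. First, $\mathcal H_N/N\to J$, since the integrals in (2.4) are uniformly integrable by Poisson domination. Second, for some $\ell$, the event $\mathcal E$ that a living $A$-particle is in $[-\ell,\ell]$ at the end satisfies $\widehat{\mathbb P}(\mathcal E)\to1$. The entropy inequality yields
$$\log\mathbb P(\mathcal E)\ge-\frac{\mathcal H_N+\log2}{\widehat{\mathbb P}(\mathcal E)}=-N(J+o(1)).$$
By translation invariance, $\mathbb P(\mathcal E)\le(2\ell N+1)\varrho(t)$. Optimizing over the control gives $\liminf t^{-1/2}\log\varrho(t)\ge-\lambda$.

### 2.3 Proof of the upper bound in (1.6)

For a measure $Q$ on $\Omega\times\mathbb T$, define
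$$I_b(Q)=\sup_{\varphi,f}\Big\{\int\big(\varphi(X_0)+Z_f\big)dQ-b\int(e^\varphi-1)\,dx\Big\}=\int H_b(\rho^0)\,dx+\sup_f\int Z_f\,dQ,\tag{2.5}$$
where $\varphi$ and $f$ are smooth and compactly supported. Define $I_a$ in the same way.

Let $\Omega(y)$ be the set of paths that meet $[y,y+1]$. Call $Q$ *regular* if its path marginal has a density $D$ with respect to $W$ and
$$\sup_y\int_{\Omega(y)}D\log(2+D)\,dW<\infty .$$
In that case Jensen's inequality gives
$$\sup_{s,y}\int_y^{y+1}\rho\log(2+\rho)(s,x)\,dx<\infty,\qquad \sup_y\kappa\big([0,1]\times[y,y+1]\big)<\infty.\tag{2.6}$$

The analytic part of the upper bound is the following lemma.

**Lemma 2.2.** *Let $Q_A,Q_B$ be regular, with $\kappa_B\le\kappa_A$ and $\rho_A\rho_B=0$ almost everywhere. Assume that*
$$W\big(\rho_B(s,X_s)=0\text{ for almost every }s\in[0,1]\big)>0.\tag{2.7}$$
*Then $\lambda\le I_a(Q_A)+I_b(Q_B)$.*

We first deduce the upper bound and then prove the lemma.

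**Step 1: A limiting pair.** Fix $\lambda'>-\limsup t^{-1/2}\log\varrho(t)$. We have to show that $\lambda\le\lambda'$.

Let $\mathcal E_N$ be the event that some $A$-particle starting at the origin survives. By translation invariance, $\varrho(t)$ is the expected number of such particles. The Poisson tail bound gives $\varrho(t)\le N\,\mathbb P(\mathcal E_N)+e^{-\frac12N\log N}$ for large $N$. Hence, along a sequence $N\to\infty$,
$$\liminf N^{-1}\log\mathbb P(\mathcal E_N)>-\lambda'.$$

Consider countably many sequences of random variables $U_k^N$, each satisfying $\limsup N^{-1}\log\mathbb Ee^{NU_k^N}\le0$. Markov's inequality and a diagonal argument provide one outcome in each $\mathcal E_N$ such that, along these outcomes,
$$\limsup_{N\to\infty}U_k^N\le\lambda'\qquad\text{for every }k .$$
We apply this to three families at once.

(a) The variables $\int F\,dQ_B^N-b\int(e^F-1)\,dW_N$, and their analogues for $A$. Their exponential moments equal one. Here $F$ runs through a countable family of bounded continuous local functions on $\Omega$, rich enough to approximate every bounded measurable local function boundedly in measure. For each $\ell$ we also include a function $F_\ell$ that vanishes outside $\Omega_\ell$, is at least one on $\Omega_\ell$, has relatively compact sublevel sets there, and satisfies $\sup_N\int(e^{F_\ell}-1)\,dW_N<\infty$. Such a function exists because the restrictions of $W_N$ to $\Omega_\ell$ are tight.

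(b) The variables $c_0\delta^{-2}N^{-1}\int_0^1Y_{\ell,\delta}-C_\ell$ from Lemma 2.1.

(c) For rational $\eta\in(0,1)$, and for $\varphi,f,\varphi',f'$ in countable dense families of test functions, the variables
$$\frac1N\sum_{B}\log\big(\eta e^{-|X_0|}+e^{\varphi(X_0)+Z_f^N}\big)+\frac1N\sum_A\big(\varphi'(X_0)+Z^N_{f'}\big)-2b\eta-b\int(e^\varphi-1)-a\int(e^{\varphi'}-1).$$
Here $e^{Z_f^N}$ is the exponential martingale of the particle's random walk associated with $f$, stopped at $\tau\wedge1$. These martingales have no common jumps, so their products are nonnegative local martingales. Conditioning on the initial positions and then using the Poisson formula gives the required moment bound. Moreover, $Z_f^N=Z_f+O(1/N)$, and both vanish outside a fixed $\Omega_\ell$.

Because of the functions $F_\ell$, the chosen empirical measures converge along a subsequence to a deterministic pair $(Q_A,Q_B)$. From (a), for all bounded measurable local $F$,
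$$\int F\,dQ_B\le\lambda'+b\int(e^F-1)\,dW,\qquad \int F\,dQ_A\le\lambda'+a\int(e^F-1)\,dW.\tag{2.8}$$
Multiples of indicators show that the path marginals have densities $D$, with $\int_{\Omega(y)}D\,dW$ bounded in $y$. Truncations of $\log(2+D)\mathbf 1_{\Omega(y)}$ then show that both measures are regular. Truncations of $|X_0|\mathbf 1_{\Omega_\ell}$ show that $|X_0|$ is $Q_B$-integrable on $\Omega_\ell\times\mathbb T$.

From (b) and (2.3) we obtain $\rho_A\rho_B=0$ almost everywhere. Recall also that $\kappa_A=\kappa_B$.

The logarithm in (c), with $Z_f$ in place of $Z_f^N$, is bounded and continuous, and it is nonnegative outside some $\Omega_\ell$. Its integral is therefore lower semicontinuous, and the bound from (c) passes to the limit. The logarithm is at least $\varphi(X_0)+Z_f$, and it is also at least $\log\eta-|X_0|$. Given a measurable set $R\subset\Omega_\ell\times\mathbb T$, use the second bound on $R$ and the first on its complement. Taking the supremum over the test functions gives
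$$I_a(Q_A)+I_b(Q_B|_{R^c})\le\lambda'+2b\eta+\int_R\Big(|X_0|+\log\frac1\eta\Big)dQ_B.\tag{2.9}$$

**Step 2: A separating curve.** On $\mathcal E_N$, no living $B$-particle crosses the surviving $A$-particle. Every point of $\operatorname{supp}Q_B$ is a limit of actual particles. Hence, for $(X,\tau)$ and $(X',\tau')$ in this support,
$$X_0<0<X_0'\quad\Longrightarrow\quad X_s\le X_s'\quad\text{for all }s\le\tau\wedge\tau'\wedge1.\tag{2.10}$$

The support contains surviving paths on both sides of the origin. To see this, apply (2.8) to indicators multiplied by $\pm k^{-1/2}$. The $B$-paths that stay in $[k,2k]$ have mass $bk+O(\sqrt k)$. The $A$-paths that meet $[k,2k]$ have mass $ak+O(\sqrt k)$. Since $\kappa_A=\kappa_B$ and $a<b$, a positive mass of the former has $\tau=\infty$ when $k$ is large. The same holds on the negative half-line.

Fix $(X^-,\infty)$ and $(X^+,\infty)$ in the support, with $X_0^-<0<X_0^+$. Fix $\ell$ such that both paths stay in $[-\ell+1,\ell-1]$.

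Let $\varepsilon>0$. Choose a compact set $K\subset\operatorname{supp}Q_B\cap\{X_0\ne0\}$ that contains these two points and satisfies $Q_B((\Omega_\ell\times\mathbb T)\setminus K)\le\varepsilon$. Let $\omega$ be a concave modulus of continuity for the paths in $K$, and put
$$\gamma(s)=\sup\big\{X_r-\omega(|s-r|)\;:\;(X,\tau)\in K,\ X_0<0,\ r\le\tau\wedge1\big\}.$$
The function $\gamma$ is continuous. Paths in $K$ that start on the left satisfy $X\le\gamma$ up to their lifetime.

Paths $(X',\tau')\in K$ that start on the right satisfy $X'\ge\gamma$ up to their lifetime. Indeed, let $s\le\tau'\wedge1$, and let $X$ and $r$ be as in the supremum. Apply (2.10) at time $r\wedge s$ and use the modulus of continuity. This gives $X_r-\omega(|s-r|)\le X_s'$. In particular, $X^-\le\gamma\le X^+$.

By translation invariance of $W$, for each rational $r$ the maximum and the minimum of $X-\gamma$ over $[0,r]$ are nonzero $W$-almost everywhere. Also, $W(X_s=\gamma(s))=0$ for each fixed $s$. Consequently, $Q_B$-almost every path in $K$ that touches $\gamma$ during $[0,\tau\wedge1]$ does so only at the moment of its death.

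**Step 3: Opening a corridor.** Let $\nu$ be the time marginal of the restriction of $\kappa_B$ to the graph of $\gamma$. It is finite and has no atoms. If $\nu=0$, put $s_0=0$. Otherwise choose $s_0\in(0,1)$ with $0<\nu([s_0,1])\le\varepsilon$. For $\delta\le1$, define
$$R_\delta=\big\{(X,\tau)\;:\;|X_s-\gamma(s)|\le\delta\text{ for some }s\in[s_0,\tau\wedge1]\big\}\subset\Omega_\ell\times\mathbb T .$$
By Step 2, $\lim_{\delta\downarrow0}Q_B(R_\delta)\le2\varepsilon$. Fix $\delta$ with $Q_B(R_\delta)\le3\varepsilon$, and put $Q_B'=Q_B|_{R_\delta^c}$. The associated density $\rho_B'$ vanishes in the corridor $\{s\ge s_0,\ |x-\gamma(s)|\le\delta\}$.

We check (2.7) for $\rho'_B$. If $\nu=0$, it holds because Brownian motion stays in the corridor with positive probability.

If $\nu\neq0$, then a positive mass of $A$-paths dies on $\gamma$ after time $s_0$, because $\kappa_A=\kappa_B$. So there is a rational $s_1\in(s_0,1)$ with
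$$Q_A\big(\tau>s_1,\ |X_{s_1}-\gamma(s_1)|<\delta\big)>0 .$$
Since $\rho_A\rho_B=0$, almost all of these paths satisfy $\rho_B(s,X_s)=0$ for almost every $s\le s_1$. By absolute continuity, the paths that have this property and lie in the open corridor at time $s_1$ have positive $W$-measure. By the Markov property, a positive measure of them stays in the corridor afterwards. This proves (2.7).

The pair $(Q_A,Q_B')$ therefore satisfies the assumptions of Lemma 2.2. Combine the lemma with (2.9), and let first $\varepsilon\downarrow0$ and then $\eta\downarrow0$. We obtain $\lambda\le\lambda'$. It remains to prove the lemma.

*Proof of Lemma 2.2.* We may assume that $J=I_a(Q_A)+I_b(Q_B)$ is finite.

*Adding surviving mass.* Let $E$ be the intersection of the event in (2.7) with $\{\sup_s|X_s|\le L\}$, where $L\ge1$ is so large that $W(E)>0$. Add $\vartheta\,W|_E\otimes\delta_\infty$ to $Q_A$, with $\vartheta>0$. This preserves all assumptions.

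For $\tau=\infty$, the variable $e^{Z_f}$ has mean one under Brownian motion. Hence $\int_EZ_f\,dW\le\int_Ee^{Z_f}dW\le2L$. The supremum on the right of (2.5) thus increases by at most $2L\vartheta$, and the entropy term is continuous at $\vartheta=0$. We may therefore assume that, for some $\mu>0$,
$$\int_{-L}^L\rho_A(s,x)\,dx\ge\mu\qquad\text{for all }s\in[0,1].\tag{2.11}$$

*Reduction to an approximation statement.* Apply the Riesz representation theorem to the supremum in (2.5). For each species $\bullet\in\{A,B\}$ it gives $g_\bullet\in L^2([0,1]\times\mathbb R)$, vanishing where $\rho_\bullet$ vanishes, such that
$$\int M_f\,dQ_\bullet=\iint m_\bullet\,\partial_xf,\qquad m_\bullet=\sqrt{\rho_\bullet}\,g_\bullet,\qquad \tfrac12\|g_\bullet\|_2^2=\sup_f\int Z_f\,dQ_\bullet .$$
By (2.1), this is the weak form of
$$\partial_s\rho_\bullet=\tfrac12\partial_x^2\rho_\bullet-\partial_xm_\bullet-\kappa_\bullet\tag{2.12}$$
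with initial value $\rho^0_\bullet$. Put $u=\rho_B-\rho_A$, $u^0=\rho_B^0-\rho_A^0$ and $g=g_B-g_A$. By segregation and (1.2),
$$m_B-m_A=\sqrt{|u|}\,g,\qquad \int S(u^0)\,dx+\tfrac12\|g\|_2^2\le J .$$

We claim that for every $T\in(\frac12,1)$ and $\alpha>0$ there is a control of cost at most $J+\alpha$ whose profile $w$ satisfies
$$\int_0^T\!\!\int_{-L}^L(w-u)^+\,dx\,ds\le\alpha.\tag{2.13}$$

This claim implies the lemma. Take $\alpha<\mu(1-T)$. By (2.11), $w$ is negative somewhere at some time $s\in(2T-1,T)$. The function $(r,x)\mapsto w(sr,\sqrt s\,x)$ is the profile of a rescaled control, whose cost is at most $s^{-1/2}(J+\alpha)$. Letting $T\uparrow1$ gives $\lambda\le J$.

To prove the claim, we use the weight $\chi(x)=1/\cosh(x/\ell)$ with $\ell\ge L$. It satisfies $|\chi'|\le\chi/\ell$ and $|\chi''|\le\chi$, and $\chi\ge\frac12$ on $[-L,L]$. Double integrals below are over $[0,T]\times\mathbb R$.

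*Smoothing and truncation.* Let $j\in C_c^\infty(0,1)$ be a probability density. For a function or measure $k$ and small $\epsilon>0$, write
$$k^\epsilon(s,x)=\int_0^1\!\!\int_0^1k(s+\epsilon^3r,\ x+\epsilon y)\,j(r)j(y)\,dr\,dy .$$
For either species, $\rho^\epsilon$, $m^\epsilon$ and $\kappa^\epsilon$ satisfy (2.12) classically. By (2.6), they and their derivatives are bounded for fixed $\epsilon$. The Cauchy–Schwarz inequality gives $(m^\epsilon)^2\le\rho^\epsilon\,(g^2)^\epsilon$.

Given $M\ge1$, choose a smooth convex $\Gamma$ on $[0,\infty)$ with
$$\Gamma=0\text{ on }[0,M],\qquad \Gamma'=1\text{ on }[3M,\infty),\qquad \Gamma''\le1/M .$$
For either species, the chain rule gives
$$\begin{aligned}
e_\bullet&:=\partial_s\Gamma(\rho^\epsilon)-\tfrac12\partial_x^2\Gamma(\rho^\epsilon)+\partial_x\big(\Gamma'(\rho^\epsilon)m^\epsilon\big)\\
&=-\Gamma'(\rho^\epsilon)\kappa^\epsilon+\Gamma''(\rho^\epsilon)\big(m^\epsilon\partial_x\rho^\epsilon-\tfrac12(\partial_x\rho^\epsilon)^2\big)\ \le\ \tfrac32\,(g^2)^\epsilon\,\mathbf 1_{\{\rho^\epsilon>M\}}.
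\end{aligned}$$
The second line bounds $e_\bullet^+$. Integrating the first line against $\chi$, and using $\Gamma\ge0$ at time $T$, bounds $\iint e_\bullet\chi$ from below. Since $|e_\bullet|=2e_\bullet^+-e_\bullet$, we obtain
$$\iint|e_\bullet|\chi\le C\sup_{s\le T}\int\rho^\epsilon\mathbf 1_{\{\rho^\epsilon>M\}}\chi\,dx+C\iint(g^2)^\epsilon\mathbf 1_{\{\rho^\epsilon>M\}}\chi.\tag{2.14}$$
For fixed $\ell$, the right-hand side tends to zero as $M\to\infty$, uniformly in $\epsilon$. This follows from (2.6) and the uniform integrability of the functions $(g^2)^\epsilon$.

Put $\beta(r)=r-\Gamma(r)$ for $r\geq0$, and extend $\beta$ as an odd function. Then $|\beta|\le3M$. Define
$$\tilde u=\beta(\rho_B^\epsilon)-\beta(\rho_A^\epsilon),\qquad \tilde m=\beta'(\rho_B^\epsilon)m_B^\epsilon-\beta'(\rho_A^\epsilon)m_A^\epsilon,\qquad e=|e_A|+|e_B| .$$
Since $\kappa_B\le\kappa_A$,
$$\partial_s\tilde u\ge\tfrac12\partial_x^2\tilde u-\partial_x\tilde m-e.\tag{2.15}$$

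Let $\epsilon\downarrow0$ along a suitable sequence. By segregation, almost everywhere,
$$\tilde u\to\beta(u),\qquad \tilde m\to\beta'(u)\sqrt{|u|}\,g=\sqrt{|\beta(u)|}\;\hat g.\tag{2.16}$$
Here $\hat g$ can be chosen with $|\hat g|\le|g|$, because concavity gives $r\beta'(r)^2\le\beta(r)$ for $r\ge0$. The convergence of $\tilde m$ also holds in $L^2$, since $\tilde m^2\le12M(g^2)^\epsilon$ and $(g^2)^\epsilon\to g^2$ in $L^1$.

We also need the initial value of $\tilde u$. Test (2.12) with the nonnegative function
$$f(s,y)=\epsilon^{-1}j\big((y-x)/\epsilon\big)\int_{s/\epsilon^3}^\infty j(r)\,dr .$$
As functions of $x$, the diffusion term is $O(\epsilon)$ and the current term is $O(\epsilon^{1/2})$ in $L^1(\chi\,dx)$. Using $\kappa_B\le\kappa_A$ again, we get $\int(u^0-u^\epsilon(0))^+\chi\to0$. Since $\tilde u\ge u^\epsilon-\Gamma(\rho_B^\epsilon)$, it follows that
$$\lim_{M\to\infty}\ \limsup_{\epsilon\downarrow0}\int\big(u^0-\tilde u(0)\big)^+\chi\,dx=0.\tag{2.17}$$

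*The approximating control.* Choose $w_0\in c+C_c^\infty(\mathbb R)$ close to $u^0$ in $L^1(\chi\,dx)$, with $\int S(w_0)\le\int S(u^0)$. This is done by replacing $u^0$ by $c$ outside a large interval and then mollifying.

Choose $h\in C_c^\infty([0,1]\times\mathbb R)$ close to $\hat g$ in $L^2$, with $\|h\|_2\le\|g\|_2$. For $\theta>0$, choose a smooth function $\sigma$ with bounded derivatives that vanishes near zero and satisfies
$$0\le\sigma(r)\le\sqrt{|r|}\le\sigma(r)+\theta .$$
The semilinear equation
$$\partial_sw=\tfrac12\partial_x^2w-\partial_x\big(\sigma(w)h\big),\qquad w(0)=w_0,$$
has a smooth bounded solution with bounded derivatives. It is the profile of the control $(w_0,\ \sigma(w)h/|w|)$, whose cost is at most $J$.

*Comparison.* Put $z=w-\tilde u$ and $G=\sigma(w)h-\tilde m$. By (2.15),
$$\partial_sz\le\tfrac12\partial_x^2z-\partial_xG+e .$$
Moreover,
$$|G|\le\sqrt{|z|}\,|h|+\xi,\qquad\text{where }\ \xi=\theta|h|+\big|\sqrt{|\tilde u|}\,h-\tilde m\big| .$$
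By (2.16),
$$\limsup_{\epsilon\downarrow0}\|\xi\|_2\le\theta\|g\|_2+\sqrt{3M}\,\|h-\hat g\|_2.\tag{2.18}$$

For $\delta>0$, choose a smooth convex function $\Psi$ that vanishes on $(-\infty,0]$, has bounded second derivative, and satisfies
$$\Psi'\le1,\qquad \Psi(z)\ge z-\delta,\qquad z\Psi''(z)\le\delta .$$
Such a function exists because $\int_0^\delta dz/z=\infty$. Put $y(s)=\int\Psi(z(s,x))\chi(x)\,dx$. Integrate by parts and use $G\,\partial_xz-\frac12(\partial_xz)^2\le\frac12G^2$. This gives
$$y'\le\frac12\int\Psi''(z)G^2\chi+\frac y2+\frac1\ell\int_{\{z>0\}}|G|\chi+\int e\chi .$$
We have the pointwise bounds
$$\tfrac12\Psi''(z)G^2\le\delta h^2+\|\Psi''\|_\infty\xi^2,\qquad \ell^{-1}|G|\mathbf 1_{\{z>0\}}\le\Psi(z)+\delta+\ell^{-2}h^2+\xi .$$
Gronwall's lemma now yields, with an absolute constant $C$,
$$\sup_{s\le T}\int z^+\chi\le C\Big[(\ell^{-2}+\delta)\|g\|_2^2+\delta\ell+\int z(0)^+\chi+\iint e\chi+\|\Psi''\|_\infty\|\xi\|_2^2+\sqrt\ell\,\|\xi\|_2\Big].\tag{2.19}$$

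Choose the parameters in the following order: $\ell$ large, $\delta$ small, $M$ large, then $w_0$, $h$ and $\theta$, and finally $\epsilon$. By (2.14), (2.17) and (2.18), the right-hand side of (2.19) can be made arbitrarily small. Finally,
$$(w-u)^+\le z^++|\tilde u-\beta(u)|+|\beta(u)-u| ,$$
and the last two terms are then small in $L^1([0,T]\times[-L,L])$. This proves (2.13) and the lemma. ∎

The proof of Theorem 1.1(i) is complete.

### 2.4 Proof of (1.7) and (1.8)

Throughout this section, $\theta=\sqrt{a/b}$.

**The first inequality in (1.7).** We work in unscaled variables. By the Mecke formula, $\varrho(t)/a$ is the survival probability of an additional $A$-particle started at the origin. Condition on its trajectory $\gamma$.

For every other particle $i$, let $q_i(s)$ be the conditional probability, given its trajectory up to time $s$, that this trajectory meets $\gamma$ during $[0,t]$. Put
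$$\Pi(s)=\prod_{\text{living }B}\big(1-(1-\theta)q_i(s)\big)\prod_{\text{other living }A}\big(1+(\theta^{-1}-1)q_i(s)\big).$$
Given the initial positions, the factors are independent martingales.

Suppose that a pair dies while the additional particle remains alive. The $B$-particle of this pair has not met $\gamma$ earlier. Its value $q$ is therefore at most the value of its partner. The product of the two removed factors is at least
$$\big(1-(1-\theta)q\big)\big(1+(\theta^{-1}-1)q\big)=1+\frac{(1-\theta)^2}{\theta}\,q(1-q)\ge1 .$$
Thus $\Pi$, set to zero when the additional particle dies, is a nonnegative supermartingale. If that particle survives, no living $B$-particle has met $\gamma$, so $\Pi(t)\ge1$.

Let $r(\gamma)$ be the sum over $x\in\mathbb Z$ of the probability that a walk from $x$ meets $\gamma$ by time $t$. The conditional survival probability is at most the mean of $\Pi$ before the annihilations at time zero. This mean equals
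$$\exp\big\{-\big[b(1-\theta)-a(\theta^{-1}-1)\big]r(\gamma)\big\}=\exp\big\{-(\sqrt b-\sqrt a)^2\,r(\gamma)\big\}.$$
The Pascal principle ([MOBC04]; [DGRS12] in continuous time) states that $r(\gamma)\ge r(0)$ for every deterministic lattice path $\gamma$ with finitely many jumps. Here $r(0)$ is the expected range of the walk, which is asymptotic to $\sqrt{8t/\pi}$. Now apply (1.6).

**The remaining inequalities in (1.7).** For $\delta>0$, let $E_\delta$ be the set of paths that avoid $[-\delta,\delta]$. Let $\zeta_\delta(x)$ be the maximum of $\theta$ and the probability of $E_\delta$ for Brownian motion started at $x$. Then $u_\delta:=b\zeta_\delta-a/\zeta_\delta$ is nonnegative and vanishes where $\zeta_\delta=\theta$. Put
$$Q_A=\frac a{\zeta_\delta(X_0)}\,W\otimes\delta_0,\qquad Q_B=Q_A+\frac{u_\delta(X_0)}{\zeta_\delta(X_0)}\,\mathbf 1_{E_\delta}W\otimes\delta_\infty .$$
This pair satisfies the assumptions of Lemma 2.2.

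For a starting point $x$ with $u_\delta(x)>0$, Jensen's inequality bounds the conditional mean of $Z_f$ given $E_\delta$ by $-\log\zeta_\delta(x)$. Therefore
$$\lambda\le\int\big[H_b(b\zeta_\delta)+H_a(a/\zeta_\delta)-u_\delta\log\zeta_\delta\big]dx=\int(1-\zeta_\delta)\Big(b-\frac a{\zeta_\delta}\Big)dx .$$
Letting $\delta\downarrow0$ gives the second inequality in (1.7). The third follows from $b-a/\zeta<b-a$ and $\int(1-\operatorname{erf}(|x|/\sqrt2))\,dx=\sqrt{8/\pi}$.

**Proof of (1.8).** The first limit follows from (1.7). For the second, let $c=b-a\downarrow0$, and note that $\|p_s\|_2^2=(4\pi s)^{-1/2}$.

Take $v=0$ and $u_0=c(1-\psi)$, where $\psi\in C_c^\infty(\mathbb R)$ and $\int p_1\psi>1$. Then $u(1,0)<0$, and the cost is $(1+o(1))\,c^2\|\psi\|_2^2/(4b)$. Optimizing over $\psi$ gives
$$\lambda\le(1+o(1))\,\frac{c^2}{4b\|p_1\|_2^2}=(1+o(1))\,\frac{\sqrt\pi}2\,\frac{c^2}b .$$

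Conversely, take any control in (1.5) with cost $O(c^2)$. Then $g=\sqrt{|u|}\,v$ satisfies $\|g\|_2=O(c)$. The profile has negative values at every time. Indeed, if it were nonnegative at some time, uniqueness and the maximum principle would keep it nonnegative afterwards.

Use the definition of $S$ with the multiplier $\vartheta p_s(x-\cdot)$. For $|\vartheta|\le\sqrt s$, this gives
$$\vartheta\big(P_su_0(x)-c\big)\le\int S(u_0)+b\,\vartheta^2\|p_s\|_2^2\Big(1+O\big(|\vartheta|/\sqrt s\big)\Big).\tag{2.20}$$
The choices $\vartheta=\pm c\sqrt s$ show that $\|P_su_0\|_\infty\le Cc/\sqrt s$.

Put $d(s)=\|u(s)-P_su_0\|_\infty$. By (1.4) and $\|\partial_xp_r\|_2=Cr^{-3/4}$,
$$d(s)\le C\int_0^s(s-r)^{-3/4}\,\|u(r)\|_\infty^{1/2}\,\|g(r,\cdot)\|_2\,dr .$$
Integrating over $s$ and using the Cauchy–Schwarz inequality, we get
$$\int_0^1d(s)\,ds\le Cc\,\Big(c+\int_0^1d(s)\,ds\Big)^{1/2}.$$
Hence $\int_0^1d(s)\,ds=O(c^{3/2})$, and there is $s\in[1-c^{1/4},1]$ with $d(s)=O(c^{5/4})$.

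At a point $x$ with $u(s,x)<0$, we then have $P_su_0(x)\le o(c)$. Insert $\vartheta=-c/(2b\|p_s\|_2^2)$ in (2.20). The result is
$$\int S(u_0)\ge(1-o(1))\,\frac{c^2}{4b\|p_s\|_2^2}=(1-o(1))\,\frac{\sqrt\pi}2\,\frac{c^2}b .$$
This proves (1.8) and completes the proof of Theorem 1.1. ∎
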